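# SESHADRI CONSTANTS AND THE SCHOTTKY PROBLEM

Claude

*Autonomous unpublished manuscript*

## Introduction

This note shows that in large genus the Jacobian locus is cut out, as an irreducible component, by a single inequality on the local positivity of the theta divisor. This solves the Schottky problem by Seshadri constants, in the weak sense of Andreotti and Mayer [AM].

Let $(A,\Theta)$ be a complex principally polarized abelian variety (p.p.a.v.) of dimension $g$. Let $Y\to A$ be the blowing-up of the origin, $E$ the exceptional divisor, and $\theta$ the class of $\Theta$ on $A$ or on $Y$. The Seshadri constant of $A$ is
$$\epsilon(A)=\sup\{\,t\ge 0 \mid \theta-tE \text{ is nef}\,\}.$$
For $t>0$ the class $\theta-tE$ is ample exactly when $t<\epsilon(A)$. Since ampleness is an open condition,
$$\mathcal S_g=\{\,A \mid \epsilon(A)\le\sqrt g\,\}$$
is a Zariski closed subset of the moduli space $\mathcal A_g$.

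Using the work of Buser and Sarnak [BS], Lazarsfeld [L1] proved that the Seshadri constant of a very general p.p.a.v. grows linearly with $g$. He also showed that $\mathcal S_g$ contains the closure $\mathcal J_g$ of the locus of Jacobians, and he asked how far Jacobians are characterized by having small Seshadri constants.

For hyperelliptic curves the answer was conjectured by Debarre [D] and recently established by Grushevsky and Shatsila [GS]: an indecomposable p.p.a.v. of dimension $g\ge4$ has $\epsilon<2$ if and only if it is a hyperelliptic Jacobian. Their proof concerns the single linear series $|2\Theta|$. Seshadri constants of Jacobians of low genus are computed in [BSz] and [K]. For a very general curve of large genus, the bounds of [L1] place the constant between $c\log g$ and $\sqrt g$.

Our main result treats the whole Jacobian locus:

**Theorem.** *If $g\ge267$, then $\mathcal J_g$ is an irreducible component of $\mathcal S_g$.*

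Removing the other components and the decomposable locus, one gets the

**Corollary.** *For $g\ge 267$ there is a Zariski open set $U\subset\mathcal A_g$, meeting $\mathcal J_g$, such that $A\in U$ is the Jacobian of a smooth curve if and only if $\epsilon(A)\le\sqrt g$.*

Other components do exist, even with indecomposable general member. For instance, the p.p.a.v.'s containing an elliptic curve of degree two have $\epsilon\le 2$ and depend on $\binom g2+1$ moduli.

The Theorem requires knowing all the subvarieties that account for the Seshadri constant of a Jacobian. If $C$ is not hyperelliptic, the subtraction map $C\times C\to J(C)$ lifts to an embedding in $Y$. Its image $\Sigma$ meets $E$ transversally along the diagonal, which is embedded in $E$ as the canonical curve (cf. [ACGH], [L1, §1]).

**Proposition.** *Let $C$ be a very general curve of genus $g\ge267$. Then $D=\theta-\sqrt g\,E$ is nef on $Y=\mathrm{Bl}_0J(C)$, and $\Sigma$ is the only irreducible subvariety $Z\subset Y$ of positive dimension with $D^{\dim Z}\cdot Z=0$.*

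In particular $\epsilon(J(C))=\sqrt g$. What matters for us is the uniqueness of $\Sigma$. It implies that along any deformation of $J(C)$ inside $\mathcal S_g$ some multiple of $\Sigma$ must deform too, and we show that no multiple can leave the Jacobian locus.

The Proposition in turn is proved by confining all curves that nearly compute the Seshadri constant to small difference varieties. For this we differentiate in the direction of moduli, in the spirit of [EKL]. We then apply Bogomolov's instability theorem, as in Reider's method (cf. [L2]), to a modification of the secant bundle on $C\times C$.

We use Nagata's inequality: *a plane curve of degree $d$ with multiplicity at least $b>0$ at each of $g\ge10$ very general points has $d>b\sqrt g$.* For square $g$ this is Nagata's theorem [N]. The general case was proved in 2026 [O]; see also [It].

The bound $267$ comes from the method, and we have no reason to think it sharp. We do not classify the other components of $\mathcal S_g$. Nor do we settle Lazarsfeld's further question, whether a very general p.p.a.v. of large dimension has $\epsilon=(g!)^{1/g}$.

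## §1. Local Positivity on Jacobians

Unless stated otherwise, $C$ is a very general curve of genus $g\ge267$, with canonical bundle $K$ and Jacobian $J$. Put
$$r=\sqrt g,\qquad V=T_0J=H^0(C,K)^*.$$
Let $\Sigma_j\subset J$ be the set of differences of two effective divisors of degree $j$.

On $C^n$, write $F_a$ for the class of a fibre of the $a$-th projection, $\Delta_{ab}$ for the diagonals, and $\gamma_{ab}=F_a+F_b-\Delta_{ab}$. These classes span $N^1(C^n)$, because $\mathrm{End}(J)=\mathbf Z$. On $C\times C$ one has $\gamma\cdot F_a=0$ and $\gamma^2=-2g$. For signs $e_a=\pm1$, the pull-back of $\theta$ under $(x_a)\mapsto\sum e_ax_a$ is
$$g\sum_a F_a+\sum_{a<b}e_ae_b\,\gamma_{ab}.\tag{1}$$
Set
$$N=r(F_1+F_2)+\gamma=(r+1)(F_1+F_2)-\Delta ,$$
and denote by $N_{ab}$ its pull-backs to $C^n$. Then $N^2=0$ and $D|_\Sigma=(r-1)N$, so $D^2\cdot\Sigma=0$. By a theorem of Ciliberto and Kouvidakis ([CK]; see [R, Corollary 1.7]), Nagata's inequality implies that $N$ is nef. We need slightly more.

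**Lemma 1.** (i) *$N$ has positive degree on every curve in $C\times C$.*

(ii) *For $n\ge3$, the class $\sum_{a<b}N_{ab}$ is ample on $C^n$.*

*Proof.* (i) Suppose that $N\cdot\Gamma=0$ for a curve $\Gamma$. The sum of $\Gamma$ and its transpose is then numerically a positive multiple of $N$. This is impossible if $r$ is irrational.

For square $g$ we use the degeneration of [CK]. As $C$ is very general, such a divisor exists for the geometric generic curve over $\mathcal M_g$. Adding its Galois conjugates, we get an effective divisor in $|M\boxtimes M(-b\Delta)|$, where $b>0$, $\deg M=b(r+1)$, and the class of $M$ is rational over $\mathbf C(\mathcal M_g)$. Every such class is a power of $K$, by the strong Franchetta theorem [M]. Say $M=K^a$. By semicontinuity, for every smooth curve of genus $g$ there is a non-zero section of $K^a\boxtimes K^a$ vanishing to order at least $b$ along $\Delta$.

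Let $C_0$ be obtained from $\mathbf P^1$ by gluing $g$ very general pairs of points $p_i,q_i$, and let $\mathcal C$ be a smoothing of $C_0$ over $\mathbf C[[t]]$ with regular total space. On the fibre square of $\mathcal C$ we obtain a section $s$ of $\omega^a\boxtimes\omega^a$, non-zero on $C_0\times C_0$ and vanishing to order at least $b$ along the diagonal. Replacing $s$ by $s(x,y)s(y,x)$, we may assume that $s$ is symmetric and $b$ is even.

At a point of the diagonal over a node, the fibre square is the quadric cone $x_1y_1=x_2y_2$, and the diagonal is a plane in it. The leading form of $s$ there vanishes to order at least $b$ along a line of the quadric surface, so it has degree at least $b$.

Now pull $s$ back to $\mathbf P^1\times\mathbf P^1$ and divide by $(x-y)^b$. The result is a symmetric form of bidegree $(br,br)$. It defines a curve of degree $br$ in $\mathrm{Sym}^2\mathbf P^1=\mathbf P^2$ with multiplicity at least $b$ at the $g$ points $p_i+q_i$. This contradicts Nagata's inequality.

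(ii) Summing over triples of indices, we reduce to $n=3$. We apply the Nakai criterion for real classes [CP]: a class is ample if and only if its top self-intersection on every subvariety is positive. Curves are covered by (i). Since $\gamma_{12}\gamma_{13}\gamma_{23}=2g$, we also have $N_{12}N_{13}N_{23}=2r^3+2g>0$.

Suppose then that $(\sum N_{ab})^2\cdot S=0$ for an irreducible surface $S\equiv\sum s_aF_a+\sum c_{ab}\gamma_{ab}$. Put $s=\sum s_a>0$ and $c=\sum c_{ab}$. On a resolution of $S$ the three classes $N_{ab}$ are nef, non-zero by (i), and mutually orthogonal. By the Hodge index theorem they are proportional.

Since $N_{ab}F_a=N_{ab}F_b$, each of them therefore has the same degree on $F_1|_S$, $F_2|_S$ and $F_3|_S$. The equality $N_{12}F_3S=N_{12}F_1S$ reads
$$r(s_1+s_2)-2gc_{12}=rs_3 .$$
Adding its three permutations gives $s=2rc$. On the other hand,
$$0=N_{12}N_{13}S=gs-2gr(c_{12}+c_{13})+2gc_{23}.$$
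Adding the permutations of this relation gives $0=3gs-4grc+2gc=g(s+2c)$. But $s$ and $c$ are positive. ∎

The essential point is the following.

**Main Lemma.** *There is a number $\rho>r$ with the following property. Let $\phi:B\to J$ be a non-constant map from a smooth connected projective curve. Put $d=\deg\phi^*\theta$, and let $m$ be the degree of the scheme $P=\phi^{-1}(0)$. If $d<\rho m$, then $\phi(B)\subset\Sigma_j$ for some $j<r$.*

We postpone its proof to §3.

*Proof of Proposition.* It suffices to show that $D|_Z$ is big for every irreducible $Z\ne\Sigma$ of positive dimension, since the case of curves gives nefness. As $D|_E$ is ample, we may assume that $Z\not\subset E$. Then $\theta|_Z$ is big.

Suppose that $D|_Z$ is not big. Then $\theta-\rho E$ is not pseudo-effective on a resolution of $Z$. By [BDPP], it is negative on a family of curves sweeping out a dense subset of $Z$. The Main Lemma shows that the image of $Z$ in $J$ lies in $\Sigma_j$ for some $j<r$. Take $j$ minimal. If $j=1$, then $Z$ is a curve in $\Sigma$, contrary to Lemma 1(i). So $j\ge2$.

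Consider the map
$$\pi:C^{2j}\to J,\qquad (x_1,\dots,x_j,y_1,\dots,y_j)\mapsto \sum x_i-\sum y_i.$$
Let $\Omega$ be the sum of the $j^2$ diagonals $\{x_i=y_k\}$. Let $N'$ be the sum of the corresponding classes $N_{ab}$, and $N''$ the sum of all the remaining $N_{ab}$. Formula (1) can be rewritten as
$$\pi^*\theta=\frac rj\,\Omega+\frac{r-j}{j}\,N'+N''.\tag{2}$$

We claim that the local equation of $\Omega$ lies in $\mathfrak m_0^j\cdot\mathcal O_{C^{2j}}$. As $j$ is less than the gonality of $C$, the Abel–Jacobi map embeds $C^{(j)}$. Hence $\mathfrak m_0$ generates the ideal of the diagonal of $C^{(j)}\times C^{(j)}$. Now $\Omega$ is defined by the determinant of the map of rank $j$ bundles
$$H^0\big(\mathcal O_C(-D_+)|_{D_-}\big)\longrightarrow H^0(\mathcal O_{D_-}),\qquad (D_+,D_-)\in C^{(j)}\times C^{(j)}.$$
This map vanishes on the diagonal, which proves the claim.

Choose a smooth projective variety $Z'$ with a generically finite surjection $Z'\to Z$ and a map $\psi:Z'\to C^{2j}$ compatible with the maps to $J$. Then $\psi$ is generically finite onto its image. By the minimality of $j$, this image is not contained in $\Omega$. So $\psi^*\Omega-jE|_{Z'}$ is effective, and (2) gives
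$$D|_{Z'}=\frac rj\big(\psi^*\Omega-jE|_{Z'}\big)+\psi^*\Big(\frac{r-j}{j}N'+N''\Big).$$
The last term is big by Lemma 1(ii). Hence $D|_Z$ is big, a contradiction. ∎

## §2. Deformations of the Difference Surface

Let $\mathcal N$ be the normal bundle of $\Sigma=C\times C$ in $Y$. The following description is valid for any non-hyperelliptic curve. In local coordinates one sees that $T_Y(-\log E)=V\otimes\mathcal O_Y(-E)$. Since $\Sigma$ is transverse to $E$, it follows that
$$\mathcal N=Q(-\Delta),$$
where $Q$ is a quotient bundle of $V\otimes\mathcal O_\Sigma$. The fibre of $Q^*$ at $(x,y)$ is $H^0(K-x-y)$. This is clear off the diagonal, and so it holds everywhere. The inclusion $\mathcal N\to Q$ is induced by the derivative $T_Y\to V\otimes\mathcal O_Y$.

The tangent space to the Siegel space at $J$ is $\mathrm{Sym}^2V$. By the local Torelli theorem, the Kuranishi space $M$ of $C$ embeds in the Siegel space, and its tangent space is the annihilator of the quadrics containing the canonical curve. A vector $\xi\in\mathrm{Sym}^2V$ determines a first-order deformation of $Y$. Denote by $\mathrm{ob}(\xi)\in H^1(\Sigma,\mathcal N)$ the image of its Kodaira–Spencer class.

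**Lemma 2.** (i) *$H^0(\Sigma,\mathrm{Sym}^i\mathcal N)=0$ for all $i>0$.*

(ii) *If $\mathrm{ob}(\xi)=0$, then $\xi$ is tangent to $M$.*

Statement (ii) is of a familiar kind (compare [AM], [Iz]). Statement (i) is what allows us to handle arbitrary multiples of $\Sigma$.

*Proof.* (i) By semicontinuity it is enough to treat one non-hyperelliptic curve. Take a simply branched triple covering $f:C\to\mathbf P^1$, and put $L=f^*\mathcal O(1)$. Let $\Gamma$ be the closure of $\{x\ne y,\ f(x)=f(y)\}$. It is a smooth irreducible curve of class $3(F_1+F_2)-\Delta$, so
$$\Gamma\cdot F_a=2,\qquad \Gamma\cdot\Delta=2g+4,\qquad\Gamma^2=8-2g.$$
For $(x,y)\in\Gamma$ one has $H^0(K-x-y)=H^0(K-f^*f(x))$, as both spaces have dimension $g-2$. Thus $Q|_\Gamma$ is a direct sum of copies of $pr_1^*L$, which has degree $6$.

Suppose that a non-zero section of $\mathrm{Sym}^iQ(-i\Delta)$ vanishes to order exactly $\ell$ along $\Gamma$. Dividing by the equation of $\ell\Gamma$ and restricting to $\Gamma$, we find
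$$6i-(2g+4)i+(2g-8)\ell\ge0,$$
so $\ell>i$. On a general fibre $C\times\{y\}$, the bundle $\mathrm{Sym}^iQ$ then has an invertible subsheaf of degree $i+2\ell>3i$.

But on this fibre $Q^*$ has rank $g-2$ and degree $3-2g$. It contains the subbundle $H^0(K-L-y)\otimes L^{-1}$ of rank $g-3$, with quotient of degree $g-6$. Hence $Q^*\otimes L$ is nef, and invertible subsheaves of $\mathrm{Sym}^iQ$ have degree at most $3i$. This is a contradiction.

(ii) Map $\mathcal N$ to $Q$ and restrict to $C\times\{y\}$. Then $\mathrm{ob}(\xi)$ becomes the image of the symmetric tensor $\xi$ under
$$V\otimes V=H^1(C,V\otimes\mathcal O_C)\longrightarrow H^1(C,Q).$$
If this image vanishes, then by Serre duality $\xi$ annihilates
$$H^0(Q^*\otimes K)=\ker\big(H^0(K-y)\otimes H^0(K)\to H^0(2K)\big).$$
A quadric containing the canonical curve passes through $y$. It is therefore the symmetrization of a tensor in $H^0(K-y)\otimes H^0(K)$, and that tensor lies in the kernel. So $\xi$ annihilates all such quadrics. ∎

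*Proof of Theorem.* Suppose that an irreducible component $S$ of $\mathcal S_g$ strictly contains $\mathcal J_g$. After adding a level structure, we have a universal family of blow-ups over $S$. The class $D$ is ample on no fibre. So by [CP] every fibre contains a subvariety $Z$ of positive dimension with $D^{\dim Z}\cdot Z\le0$.

The relative Hilbert scheme has countably many components, all proper over $S$. Hence one component whose members satisfy this inequality surjects onto $S$. In it choose an analytic disc, with coordinate $u$, whose centre lies over a very general Jacobian $J$ and whose other points do not lie over $\mathcal J_g$.

By the Proposition, the top-dimensional cycle of the central member is a multiple of $\Sigma$. Let $\mathcal Z$ be a three-dimensional irreducible component of the total space of this flat family. Its central fibre is $k\Sigma$, as a cycle, for some $k\ge1$.

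Choose coordinates $\tau=(\tau',\tau'')$ on the Siegel space, centred at $J$, in which $M=\{\tau''=0\}$. Along the disc,
$$\tau''(u)=u^n\xi+O(u^{n+1})\qquad\text{with } n\ge1,\ \xi\ne0 .$$
The difference surfaces over $M$ form a submanifold of the universal blow-up. Cover $\Sigma$ by finitely many charts $(x_\alpha,y_\alpha,\tau)$ of the universal blow-up, with $x_\alpha\in\mathbf C^2$ and $y_\alpha\in\mathbf C^{g-2}$, in which this submanifold is $\{y_\alpha=0,\ \tau''=0\}$. On overlaps,
$$y_\alpha=G_{\alpha\beta}\,y_\beta+c_{\alpha\beta}\,\tau''\tag{3}$$
for holomorphic matrices $G_{\alpha\beta}$ and $c_{\alpha\beta}$. Restricted to $\Sigma$, the $G_{\alpha\beta}$ are transition matrices for $\mathcal N$, and the cocycle $c_{\alpha\beta}\xi$ represents $\pm\mathrm{ob}(\xi)$. Here $\xi$ is viewed as the tangent vector $(0,\xi)$, which is not tangent to $M$.

After shrinking, the part of $\mathcal Z$ in each chart is a $k$-sheeted branched covering of a polydisc in the variables $(x_\alpha,u)$. The elementary symmetric functions
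$$\sigma_{\alpha,i}(x_\alpha,u)\in\mathrm{Sym}^i\mathbf C^{g-2}\qquad(1\le i\le k)$$
of the $k$ values of $y_\alpha$ are holomorphic, and they vanish at $u=0$. Put
$$\kappa=\min\Big\{\,n,\ \min_{\alpha,i}\ \frac{\mathrm{ord}_u\,\sigma_{\alpha,i}}{i}\Big\}>0 .$$
After a base change we may assume that $\kappa$ is an integer.

The functions $\tilde y_\alpha=y_\alpha/u^\kappa$ are locally bounded on $\mathcal Z$. So the closure of $\mathcal Z\cap\{u\ne0\}$ in the coordinates $(x_\alpha,\tilde y_\alpha,u)$ is still a $k$-sheeted branched covering of the polydisc. By (3), these new charts glue together. Over $u=0$ they form an affine bundle on $\Sigma$, in which the limit of $\mathcal Z$ is a cycle that is finite of degree $k$ over $\Sigma$. There are two cases.

If $\kappa<n$, the gluing over $u=0$ is $\tilde y_\alpha=G_{\alpha\beta}\tilde y_\beta$, so the bundle is $\mathcal N$ itself. The elementary symmetric functions of the limit cycle are global sections of the bundles $\mathrm{Sym}^i\mathcal N$. By the choice of $\kappa$, one of them is non-zero. This contradicts Lemma 2(i).

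If $\kappa=n$, the gluing is $\tilde y_\alpha=G_{\alpha\beta}\tilde y_\beta+c_{\alpha\beta}\xi$. The fibrewise barycentre of the limit cycle is a holomorphic section of this affine bundle. Hence $\mathrm{ob}(\xi)=0$, contradicting Lemma 2(ii). ∎

## §3. Proof of the Main Lemma

In this section $e=2.718\ldots$. The hypothesis $g\ge267$ says that $e/r<1/6$. We can therefore fix $\rho>r$ such that
$$\frac{e\rho}{g}+\frac{\rho^2}{2g}<\frac23 .\tag{4}$$
Let $\phi:B\to J$ satisfy $d<\rho m$, and put $h=ed/g$. Then (4) gives $h<m/6$.

Let $\mathcal L$ be the pull-back to $B\times C$ of a normalized Poincaré bundle. It has degree zero on the fibres of both projections, and it is trivialized on $P\times C$. Write $\mathcal L_p$ for its restriction to $B\times\{p\}$. The plan is to construct a rational section of $\mathcal L$ having few poles on the fibres $\{b\}\times C$.

**Step 1.** *Let $R$ be the quotient of $V\otimes\mathcal O_B$ by the saturation of $T_B$. Then $R$ has a non-zero semistable quotient bundle $R_0$ of slope less than $h$.*

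Since $(g!)^{1/g}>g/e$, a dimension count gives, for large $k$, a non-zero section $s\in H^0(J,k\Theta)$ with multiplicity $\ell>kg/e$ at the origin. Let $\nu$ be its multiplicity along $\phi(B)$. This curve passes through the origin, so $\nu\le\ell$.

The derivatives of $s$ of order $\nu$ define a non-zero section of $\mathrm{Sym}^\nu R^*\otimes\phi^*\mathcal O(k\Theta)$, which vanishes on $(\ell-\nu)P$. Let $h_0$ be the smallest Harder–Narasimhan slope of $R$. The largest slope of $\mathrm{Sym}^\nu R^*$ is $-\nu h_0$, so $kd-\nu h_0\ge(\ell-\nu)m$. Thus
$$\nu(m-h_0)\ \ge\ \ell m-kd\ >\ \ell(m-h)\ >\ 0 .$$
As $\nu\le\ell$, this forces $h_0<h$.

To state the next step, let
$$0\to\mathcal O\to\mathrm{At}\to pr_C^*T_C\to0\tag{5}$$
be the Atiyah sequence of first-order differential operators on $\mathcal L$ in the direction of $C$. The trivial connection splits it over $P\times C$. For $p\in C$, let $\mathcal T_p\subset\mathrm{At}|_{B\times\{p\}}$ be the subsheaf of sections whose restriction to $P$ lies in this splitting. It is an extension of $\mathcal O_B$ by $\mathcal O_B(-P)$, and so it has degree $-m$.

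**Step 2.** *For general $p\in C$, the bundle $\mathcal T_p$ has a quotient line bundle of degree less than $h-m$.*

Write $P=\sum m_ib_i$. The data $(C,B,\phi,b_i,m_i)$ are parametrized by countably many varieties. Stratify these into smooth pieces on which the map to the moduli space of $C$ has constant rank. As $C$ is very general, our data lie on a piece where this map is a submersion.

So over the Kuranishi space $M$ of $C$ there are a deformation $\mathbf B\to M$ of $B$, sections $\mathbf b_i$ extending the $b_i$, and a map from $\mathbf B$ to the universal Jacobian $\mathbf J$. This map extends $\phi$ and sends the divisor $\sum m_i\mathbf b_i$ into the zero section.

Let $\mathcal U\subset\phi^*T_{\mathbf J}$ be the subsheaf of sections whose restriction to $P$ is tangent to the zero section. It is an extension
$$0\to V\otimes\mathcal O_B(-P)\to\mathcal U\to H^1(T_C)\otimes\mathcal O_B\to0 .$$
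Vector fields on $\mathbf B$ that are tangent to the $\mathbf b_i$ preserve the ideal of $\sum m_i\mathbf b_i$. So the derivative of $\mathbf B\to\mathbf J$ sends $T_{\mathbf B}(-\log\sum\mathbf b_i)|_B$ into $\mathcal U$. This bundle surjects onto $H^1(T_C)\otimes\mathcal O_B$, with kernel $T_B(-\sum b_i)$. Dividing $\mathcal U$ by its image, we see that the projection $V\otimes\mathcal O_B(-P)\to R_0(-P)$ extends to a homomorphism
$$\mathcal U\longrightarrow R_0(-P).\tag{6}$$

First-order deformations of a curve together with a line bundle are classified by $H^1$ of the Atiyah bundle. Hence applying $R^1pr_{B*}$ to (5) yields the pull-back of the tangent sequence of $\mathbf J\to M$. Under this identification, the trivial connection corresponds to the tangent space of the zero section.

The coboundary of $0\to\mathrm{At}\to\mathrm{At}(p)\to\mathrm{At}(p)|_{B\times\{p\}}\to0$, which is the Schiffer variation at $p$, therefore gives a map $\mathcal T_p\to\mathcal U$. On $\mathcal O_B(-P)$ it is multiplication by a vector $v_p\in V$ representing the point $p$ of the canonical curve.

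The vectors $v_p$ span $V$. So for general $p$ the composition of $\mathcal T_p\to\mathcal U$ with (6) is non-zero. By the semistability of $R_0$, its image has slope less than $h-m$. This is less than the slope $-m/2$ of $\mathcal T_p$. The image therefore has rank one, and it is the required quotient.

**Step 3.** *Application of Bogomolov's theorem.*

Let $\mathcal L_1,\mathcal L_2$ be the two pull-backs of $\mathcal L$ to $B\times C\times C$. They are identified on $B\times\Delta$ and on $P\times C\times C$, compatibly on the intersection. So they are identified on the sum $H$ of these two divisors. Let
$$\mathcal E\subset\mathcal L_1\oplus\mathcal L_2$$
be the sheaf of pairs of sections that agree on $H$. It is a rank two bundle, and it sits in an exact sequence
$$0\to\mathcal L_1(-H)\to\mathcal E\to\mathcal L_2\to0.\tag{7}$$

Write $\mathcal E_{xy}$ for its restriction to $B\times\{(x,y)\}$, a bundle of degree $-m$. For $x\neq y$, this consists of the sections of $\mathcal L_x\oplus\mathcal L_y$ whose components agree on $P$. On the diagonal one has
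$$\mathcal E_{pp}\cong\mathcal T_p\otimes\mathcal L_p .\tag{8}$$
To see this, take a coordinate at $p$ and a local frame of $\mathcal L$ extending the trivialization on $P\times C$. Send a pair $(f_1,f_2)$ to the value at $x=y=p$ of the operator
$$f_1\,\partial-\frac{f_1-f_2}{x-y},$$
tensored with the frame. By the Leibniz rule the result is independent of the frame. If $\zeta$ is a local equation of $P$, then the basis $(1,1),\ (\zeta(x-y),0)$ of $\mathcal E$ goes to the basis $\partial,\ -\zeta$ of $\mathcal T_p$. This proves (8).

For a rational number $a>r$, the class $a(F_1+F_2)+\gamma$ is ample, because $N$ is nef. Let $T\subset C\times C$ be a general member of a very ample linear series proportional to this class. Put $m'=\Delta\cdot T$, and let $d'$ be the degree of $\theta$ on $T$ under the subtraction map. By (1),
$$\frac{d'}{m'}=\frac{g(a+1)}{a+g},\qquad \frac{m'}{(F_1+F_2)\cdot T}=1+\frac ga<r+1 .\tag{9}$$
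The first ratio tends to $r$ as $a\to r$. We fix $a$ so that $d'<\rho m'$.

On $B\times T$, the bundle $\mathcal L_1\otimes\mathcal L_2^{-1}$ is pulled back from the Poincaré bundle on $J\times J$. Since $J$ has Picard number one, its self-intersection is proportional to $d$ for fixed $T$, and to $d'$ for fixed $B$. It thus equals $-2dd'/g$, the constant being found by taking both curves to be $C$. Writing $\delta=c_1^2-4c_2$, we obtain from (7)
$$\delta(\mathcal E|_{B\times T})=(\mathcal L_1-\mathcal L_2-H)^2=2mm'-\frac{2dd'}g .$$

The curve $T$ meets $\Delta$ in $m'$ distinct points $(p,p)$, and we may assume that Step 2 applies to each of them. By (8), each $\mathcal E_{pp}$ has a quotient line bundle of some degree $q<h-m$. Let $\mathcal F\subset\mathcal E|_{B\times T}$ be the kernel of the map onto these $m'$ line bundles. Each such elementary modification increases $\delta$ by $-2m-4q>2m-4h$. Therefore, by (4),
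$$\delta(\mathcal F)>4mm'\Big(1-\frac hm-\frac{dd'}{2gmm'}\Big)>\frac43\,mm' .$$

Bogomolov's theorem (see [L2]) now provides an invertible subsheaf $\mathcal A\subset\mathcal F$ such that the class $\eta=2c_1(\mathcal A)-c_1(\mathcal F)$ satisfies $\eta^2\ge\delta(\mathcal F)$ and is positive on ample classes.

Let $-n$ and $-n'$ be the degrees of $\mathcal A$ on $B\times\{\mathrm{pt}\}$ and on $\{\mathrm{pt}\}\times T$. Both $n$ and $n'$ are non-negative, as $\mathcal A$ maps non-trivially to one of the $\mathcal L_i$. The corresponding degrees of $\eta$ are $m-2n$ and $2m'-2n'$. By the Hodge index theorem they are positive, and twice their product is at least $\eta^2$. Hence
$$\Big(1-\frac{2n}m\Big)\Big(1-\frac{n'}{m'}\Big)>\frac13 .$$
Both factors lie in $(0,1]$, so
$$n<\frac m3,\qquad n'<\frac23\,m'.\tag{10}$$

**Step 4.** *Descent to $C$.*

The curves $T$ sweep out a dense subset of $C\times C$. So by (10), for general $(x,y)$ the bundle $\mathcal E_{xy}$ has a line subbundle $\mathcal G_{xy}$ of degree greater than $-m/3$. This is its unique destabilizing subbundle. By the relative Harder–Narasimhan filtration, the $\mathcal G_{xy}$ come from a rank one subsheaf $\mathcal G\subset\mathcal E$. For general $T$, the sheaves $\mathcal G$ and $\mathcal A$ coincide at the generic point of $B\times T$.

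The kernels of the two projections of $\mathcal E_{xy}$ have degree $-m$. Hence both maps $\mathcal G\to\mathcal L_i$ are non-zero. Their ratio is a rational section $\sigma(x,y)$ of $\mathcal L_1\otimes\mathcal L_2^{-1}$. We claim that
$$\sigma(x,y)\,\sigma(y,z)=\sigma(x,z).\tag{11}$$

Indeed, take $x,y,z$ general. Let $(s_1,s_2)$ and $(t_1,t_2)$ be the components of the inclusions of $\mathcal G_{xy}$ and $\mathcal G_{yz}$. Then $(s_1t_1,s_2t_2)$ defines a non-zero map
$$\mathcal G_{xy}\otimes\mathcal G_{yz}\otimes\mathcal L_y^{-1}\longrightarrow\mathcal E_{xz},$$
whose source has degree greater than $-2m/3$. The quotient $\mathcal E_{xz}/\mathcal G_{xz}$ has degree less than $-2m/3$. So the map factors through $\mathcal G_{xz}$, and this is (11).

Fix a general point $z\in C$. For general $b\in B$, the restriction of $\sigma(\,\cdot\,,z)$ to $\{b\}\times C$ is a non-zero rational section $f$ of the line bundle $\phi(b)$. Write $\mathrm{div}(f)=D_+-D_-$, where $D_+$ and $D_-$ are effective of degree $j$ and have disjoint supports. By (11), on $\{b\}\times C\times C$ we have
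$$\sigma(x,y)=f(x)/f(y).$$

For general $T$ and $b$, the curve $T$ misses the finitely many points at which zeros and poles of this section meet. So $\sigma$ has exactly $j\,(F_1+F_2)\cdot T$ poles on $\{b\}\times T$, counted with multiplicity. But there $\sigma$ is the ratio of the two maps $\mathcal A\to\mathcal L_i$, so it has at most $n'$ poles. By (9) and (10),
$$j\le\frac{n'}{(F_1+F_2)\cdot T}<\frac23\,(r+1)<r .$$
Thus $\phi(b)\in\Sigma_j$ for general $b$, and hence $\phi(B)\subset\Sigma_j$. ∎
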